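\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,times}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}\newcommand{\N}{\mathbb N}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}\newcommand{\id}{\mathrm{id}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Smooth Hamiltonian torus maps\\ with round rotation sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a planar convex body is the rotation set of an area-preserving $\cC^\infty$ diffeomorphism of the two-torus whenever its boundary is $\cC^2$, has positive curvature and satisfies a Diophantine condition. In particular, the disk of radius $\sqrt3$, and the disk of almost every radius, is the rotation set of a smooth Hamiltonian diffeomorphism. The proof combines total positivity of spline subdivision with a smoothing procedure based on commutators of shears.
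\end{abstract}

\section{Introduction}

The \emph{rotation set} of a lift $F\colon\R^2\to\R^2$ of a torus homeomorphism homotopic to the identity is
\begin{equation}
\rho(F)=\Big\{\lim_{i\to\infty}\frac{F^{n_i}(z_i)-z_i}{n_i}\ \Big|\ z_i\in\R^2,\ n_i\to\infty\Big\}.
\end{equation}
Misiurewicz and Ziemian \cite{MZ89} showed that it is compact and convex, and a basic problem of the theory is to decide which convex sets occur. Kwapisz realised every rational polygon by a smooth diffeomorphism \cite{Kw92} and found a $\cC^1$ example with infinitely many vertices \cite{Kw95}. Boyland, de Carvalho and Hall \cite{BCH} described a family of homeomorphisms with further non-polygonal rotation sets. An obstruction was found by Le Calvez and Tal \cite{LCT}: a boundary segment of irrational slope has no rational point in its interior. For sets with empty interior, see \cite{Liu} and its references.

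The examples just mentioned have countably many extreme points, all but at most two of which are rational. Rational polygons are also $\cC^0$-generic, with or without preservation of area \cite{Pa,GK}. In their study of the kicked Harper model, a family of Hamiltonian maps composed of two shears, J\"ager, Koropecki and Tal \cite[\S7.4]{JKT} record the question whether a set such as a disk can be a rotation set at all, even for a homeomorphism. We show that disks occur for smooth Hamiltonian maps.

Call a compact convex set $K\subset\R^2$ an \emph{oval} if its boundary is a $\cC^2$ curve of positive curvature. It is \emph{Diophantine} if there are $c,\tau>0$ with
\begin{equation}\label{e.dio}
\mathrm{dist}(p,\,q\,\partial K)\ge c\,q^{-\tau}\qquad\text{for all }p\in\Z^2,\ q\in\N .
\end{equation}

\begin{thm}\label{t.main}
Let $K$ be a Diophantine oval and $v_0\in\mathrm{int}(K)$. There is an area-preserving $\cC^\infty$ diffeomorphism of $\T^2$, isotopic to the identity, with a lift $F$ such that $\rho(F)=K$ and the mean rotation vector of Lebesgue measure is $v_0$.
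\end{thm}

The diffeomorphism is Hamiltonian when $v_0=0$, and the hypothesis is satisfied in many cases.

\begin{cor}\label{c.disk}
The closed disk of radius $\sqrt3$ about the origin is the rotation set of a $\cC^\infty$ Hamiltonian diffeomorphism of $\T^2$. The same holds for Lebesgue almost every radius.
\end{cor}

\begin{cor}\label{c.translate}
Almost every translate of any oval is the rotation set of an area-preserving $\cC^\infty$ diffeomorphism of $\T^2$.
\end{cor}

These rotation sets have no corners, no edges and no rational boundary points. In particular, there is no direction in which the maximal speed is attained by a periodic orbit. The theorem does not cover ovals with rational boundary points, such as the disk of radius one.

The proof has two parts. The first takes place in $\T^3$. Following Schwartzman and Fried \cite{Sch,Fr}, we bound the rotation set of a flow by tori that orbits cross in one direction only. We build a sequence of arrangements of such tori, whose classes approximate the supporting lines of $K$ and whose intersection curves supply the orbits. Each arrangement is obtained from the previous one by concentrating its defining functions on thin slabs, in the manner of de Bruijn's dual of a multigrid \cite{dB}, and then applying spline subdivision. Each flow differs from its predecessor by surgeries on small disks.

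These surgeries are far from small in $\cC^1$. However, every disk flows intact through many disks of the previous generation. In the second part we write each surgery as a product of shears, distribute the factors over these passages, and treat all factors in one disk simultaneously. Repeating this moves all surgeries to the first generation, with bounds on every derivative. That shears become small under anisotropic rescaling is an idea from Turaev's work on universal dynamics \cite{Tu}. Approximation by shears is studied by Berger and Turaev \cite{BT}, and a decomposition into shears and a small correction appears in \cite{Sei}. The use of commutators to act on many small regions at once is related to Avila's construction of distortion elements \cite{Av}.

Section~\ref{s.prelim} fixes terminology. Section~\ref{s.shears} contains the two facts about shears, one of which is proved in the appendix. The arrangements are constructed in Section~\ref{s.webs} and the flows in Section~\ref{s.flows}. Section~\ref{s.proof} proves the results above, and Section~\ref{s.questions} lists some questions.

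\section{Preliminaries}\label{s.prelim}

\subsection{Rotation sets and vectors}

Rotation sets and mean rotation vectors are unchanged by conjugacies homotopic to the identity. The only other fact we need is the following.

\begin{prop}[\cite{MZ89,MZ91}]\label{p.cont}
In the $\cC^0$ and Hausdorff topologies, $F\mapsto\rho(F)$ is upper semicontinuous. It is continuous at every $F$ whose rotation set has non-empty interior.
\end{prop}

\subsection{Area-preserving maps of the square}

Let $\cD$ be the group of area-preserving $\cC^\infty$ diffeomorphisms of $\R^2$ with compact support in $(-1,1)^2$. We use three standard consequences of the theorems of Moser and Smale \cite{Mo,Sm}. Two area forms on a square that agree near the boundary and have equal integrals differ by a diffeomorphism supported in the interior. Every element of $\cD$ is joined to the identity by a smooth path in $\cD$. Finally, given two finite families of disjoint embeddings of closed rectangles into an open disk or the plane, all with the same constant positive Jacobian, a compactly supported area-preserving diffeomorphism carries one family to the other.

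\subsection{Flows and surgery}

A \emph{flow} is a smooth, closed, nowhere vanishing $2$-form $\Omega$ on $\T^3=\R^3/\Z^3$, with coordinates $(x_1,x_2,t)$. Its orbits are those of the vector field $X$ with $\Omega=i_X(dx_1\wedge dx_2\wedge dt)$. Thus $du(X)$ has the sign of $du\wedge\Omega$, and $\Omega$ gives transversals an area form that is preserved by holonomy. We write $\Omega\cong\Omega'$ if one flow is the pullback of the other by a diffeomorphism homotopic to the identity, and call this an \emph{equivalence}.

Let $\Sigma$ be a finite union of disjoint transverse disks, and $g$ an area-preserving diffeomorphism supported in their interiors. Cutting along $\Sigma$ and regluing by $g$ gives the \emph{surgery} $\Omega[g]$, in which an orbit arriving at $z\in\Sigma$ continues from $g(z)$. We identify the reglued manifold with $\T^3$ by a diffeomorphism that is the identity away from the disks. The cohomology class of the flow is unchanged. If the disks are pushed along the flow through disjoint embedded cylinders, the factors of a composition $g=g_k\circ\dots\circ g_1$ may be inserted at $k$ successive positions. This changes $\Omega[g]$ by an equivalence supported near the cylinders.

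\section{Products of shears}\label{s.shears}

Write $H_\varphi(x,y)=(x+\varphi(y),y)$, $V_\psi(x,y)=(x,y+\psi(x))$ and $[f,g]=fgf^{-1}g^{-1}$. We call $\varphi,\psi$ the \emph{profiles} of the shears. By cutting off three linear shears, fix a map $J$ of the form $HVH$, with smooth compactly supported profiles, such that $J(x,y)=(-y,x)$ on $[-10,10]^2$. A smooth profile is \emph{small} if it is supported in $(-2,2)$ and bounded by $1/\mathrm{Lip}(J^{-1})\le1$. For small profiles, $[H_\varphi,V_\psi]$ is supported in $[-3,3]^2$.

\begin{definition}
A \emph{letter} is a map given in the form
\[
[H_\varphi,V_\psi]\circ[H_{\tilde\varphi},V_{\tilde\psi}]^{-1}\circ e,
\]
where the four profiles are small and $e$ is an area-preserving diffeomorphism supported in $[-3,3]^2$. Its \emph{$r$-size} is the largest $\cC^r$ norm of its profiles, and its \emph{$r$-error} is $\|e-\id\|_{\cC^r}$.
\end{definition}

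Every element of $\cD$ is a letter with zero profiles. The next result, proved in the appendix, trades error for length.

\begin{prop}\label{p.approx}
Let $g\in\cD$ and $r,k\in\N$. For all sufficiently large $M$, the map $g$ is a product of $M$ letters of $r$-size at most $1$ and $r$-error at most $M^{-k}$.
\end{prop}

We now replace variable vertical shears by horizontal ones. For small $\psi$ put $\widetilde V_\psi=J^{-1}H_{-\psi}J$. This map equals $V_\psi$ on $[-9,9]^2$, moves points by at most $1$, and equals $H_{-\psi}$ where $|x|$ is large. So $[H_\varphi,\widetilde V_\psi]$ agrees with $[H_\varphi,V_\psi]$ on $[-5,5]^2$, and it is the identity where $|y|>3$ or $|x|$ is large. Hence there is an absolute constant $R$ such that, for small profiles,
\begin{equation}\label{e.spare}
[H_\varphi,\widetilde V_\psi]=[H_\varphi,V_\psi]\circ j,\qquad \mathrm{supp}\,j\subset T:=\{5\le|x|\le R-1,\ |y|\le3\}.
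\end{equation}
We call $T$ the \emph{spare zone}. Maps supported there commute with all letters. We take $R$ so large that the profiles of $J$ are supported in $(-R/2,R/2)$ and bounded by $R/100$. Let $Q=[-R,R]^2$.

\begin{prop}\label{p.compress}
For every $P\in\N$ there are $A,\nu_*>0$ and constants $C_r\ge1$ with the following property. For $\nu\le\nu_*$, define disjoint embeddings $Q\to(-1,1)^2$ by
\begin{equation}\label{e.standard}
\iota_p(x,y)=\big(\nu x,\ (y+4Rp)/A\big),\qquad p=1,\dots,P.
\end{equation}
Given letters $\ell_1,\dots,\ell_P$, there are maps $j_p$ supported in $T$ and a product of eight letters that equals $\iota_p\ell_pj_p\iota_p^{-1}$ on $\iota_p(Q)$ and the identity elsewhere. For every $r$, if the $\ell_p$ have $r$-size at most $\sigma$ and $r$-error at most $\eps$, then the eight letters have $r$-size at most $C_r(\nu\sigma+\nu^{-r})$ and $r$-error at most $\nu^{-r}\eps$.
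\end{prop}

\begin{proof}
In the two commutators of $\ell_p$, replace $V$ by $\widetilde V$. By \eqref{e.spare} this multiplies $\ell_p$ by a map $j_p$ supported in $T$. The commutators become a word in shears with eight vertical factors, \emph{whose profiles do not depend on $p$}. The horizontal profiles sum to zero, and so do the vertical ones.

Form a single word as follows. Where the $p$-th word has a horizontal profile $f_p$, use $\nu\sum_pf_p(Ay-4Rp)$. Where all the words have the vertical profile $f$, use $f(x/\nu)/A$. On the band $|Ay-4Rp|\le R$, the new word is conjugate by $\iota_p$ to the $p$-th word. Points outside these bands are moved only by the vertical factors, which cancel.

Write the new word as $H_{a_1}V_{b_1}\cdots H_{a_8}V_{b_8}H_{a_9}$, and let $A_i,B_i$ be the partial sums of the $a_i,b_i$. Since $A_9=B_8=0$, it equals the telescoping product
\[
\prod_{i=1}^8[H_{A_i},V_{B_i}]\circ[H_{A_{i+1}},V_{B_i}]^{-1}.
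\]
These profiles are small if $A$ is large and $\nu_*\le1/A$ is small, and their norms are as stated. Attach to the last letter the product of the conjugated errors $\iota_pe_p\iota_p^{-1}$. These have disjoint supports, which gives the error bound.
\end{proof}

\section{Webs of tori}\label{s.webs}

\subsection{Subdivision matrices}

For $N=3,9,27,\dots$ define $S=S_N$ by $S_{ji}=a_{j-Ni}$, where
\[
\sum_da_dz^d=N^{-3}\big(z^{-(N-1)/2}+\dots+z^{(N-1)/2}\big)^4 .
\]
This is the subdivision matrix of cubic splines. We have $S_{3N}=S_3S_N$. The rows $3i-1,3i,3i+1$ of $27S_3$ are $(10,16,1)$, $(4,19,4)$, $(1,16,10)$, placed in the columns $i-1,i,i+1$. The \emph{band} of row $j$ is its support $\{i:|j-Ni|\le2N-2\}$. Let $i(j)$ be the integer nearest to $j/N$. The formula gives the following properties.
\begin{itemize}
\item[(S1)] The band of $j$ contains $i(j)$ and $i(j)\pm1$. Four consecutive bands cover at most four columns, and seven cover at most five.
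\item[(S2)] $S$ maps the sequences $1$, $i$, $i^2-\frac13$ to $1$, $j/N$, $(j^2-\frac13)/N^2$.
\item[(S3)] Second differences of consecutive rows have $\ell^1$ norm at most $4N^{-2}$. Third differences have the form $N^{-3}(1,-3,3,-1)$.
\end{itemize}
We need a case of the Schoenberg--Whitney property of splines \cite{SW,Jia}, which we verify directly.

\begin{lem}\label{l.tp}
A minor of $S$ of order at most three is positive if its diagonal entries are non-zero. Otherwise it vanishes for every matrix with the same zero entries as $S$.
\end{lem}

\begin{proof}
The bands are intervals moving to the right. So a zero entry is the corner of a block of zeros extending to the upper right or lower left. This proves the second claim. It also shows that a minor with non-zero diagonal and a zero next to the diagonal factors into smaller minors. We consider the remaining minors.

Let $N=3$. For two adjacent columns, the ratios of non-zero entries are $\frac1{16},\frac4{19},\frac58,\frac85,\frac{19}4,16$. For columns two apart they are $\frac1{10},1,10$. Both lists increase, which settles order two. In order three the columns must be consecutive. After dividing each row by its middle entry, the pairs of outer entries are chosen in order from
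\[
(16,0),\ (\tfrac{19}4,0),\ (\tfrac85,0),\ (\tfrac58,\tfrac1{16}),\ (\tfrac4{19},\tfrac4{19}),\ (\tfrac1{16},\tfrac58),\ (0,\tfrac85),\ (0,\tfrac{19}4),\ (0,16),
\]
and the middle row gives one of the three middle points. This chain is convex, and strictly so at those points. So all these minors have the sign of the central one, which is $729/27^3$.

To pass from $N$ to $3N$, take rows $j_s$ and columns $i_s$ with non-zero diagonal. The integer intervals
\[
[\alpha_s,\beta_s]=\{p:(S_3)_{j_sp}>0,\ (S_N)_{pi_s}>0\}
\]
are non-empty. The first condition defines intervals of three elements moving weakly to the right, and the second defines intervals moving by at least three at each step. So $\beta_t-\alpha_s\ge t-s$ for $s\le t$, and we can choose $p_s\in[\alpha_s,\beta_s]$ strictly increasing. This gives a positive term in the Cauchy--Binet formula, whose terms are all non-negative.
\end{proof}

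Fix $\eps_N>0$ so that the non-zero minors in the lemma stay bounded below by a positive constant when the non-zero entries of $S$ are changed by at most $\eps_N$. Call such a perturbation \emph{admissible}. We use these matrices with $i\in\Z/m$ and $j\in\Z/Nm$, where $m$ is a large power of three. Inequalities between nearby indices refer to representatives in $\Z$. Minors of order three with cyclically ordered rows and columns are still non-negative: cut the circle outside the three bands, and note that cyclic permutations of three elements are even.

\subsection{Integer covectors}

For $\theta\in\R/\Z$ let $n(\theta)=(\cos2\pi\theta,\sin2\pi\theta)$, and let $z(\theta)\in\partial K$ be the point with this outer normal. Define linear forms on $\R^3$ by
\[
\omega_\theta(x,t)=\langle tz(\theta)-x,\,n(\theta)\rangle .
\]
Then $K=\{v:\omega_\theta(v,1)\ge0\text{ for all }\theta\}$. The support function of an oval is $\cC^2$, so $\omega$ is $\cC^2$ in $\theta$. Moreover $\omega'_\theta(x,t)=\langle tz-x,n'\rangle$, and $\omega''+4\pi^2\omega$ is a positive multiple of $t$. Hence $\det(\omega,\omega',\omega'')>0$. Fix $0<\kappa<1/(1+\tau)$. The next lemma is the only place where \eqref{e.dio} is used.

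\begin{lem}\label{l.cov}
Let $\eps,c_0>0$. If $m$ is large and $\mu\ge c_0m^{2-\kappa}$, there are integer covectors $k_i$, $i\in\Z/m$, such that the coordinates of $k_i$ in the basis $\mu(\omega,\omega'/m,\omega''/m^2)$ at $\theta=i/m$ are within $\eps$ of $(1,0,-\frac16)$.
\end{lem}

\begin{proof}
By transference \cite[Ch.~XI]{Ca}, a lattice in $\R^3$ has covering radius at most $C/L$ if its dual has no non-zero vector shorter than $L$. Apply this to the integer covectors, written in the given basis. If the lemma fails, then for arbitrarily large $m$ there is a non-zero $(p,q)\in\Z^2\times\Z$ on which the three basis forms are bounded independently of $m$. This gives $|(p,q)|\le Cm^\kappa$ and $|qz(\theta)-p|\le Cm^{\kappa-1}$. Thus $q\ne0$, and \eqref{e.dio} yields $m^{-\kappa\tau}\le C'm^{\kappa-1}$, a contradiction.
\end{proof}

We write $o(1)$ for quantities that can be made as small as we wish by taking $\eps$ small and $m$ large. Taylor's formula gives the following properties.
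\begin{itemize}
\item[(K1)] For bounded $a$, the coordinates of $k_{i+a}$ in the basis at $i/m$ are $(1,a,\frac{a^2}2-\frac16)+o(1)$.
\item[(K2)] If $k'_j$ are the covectors for $(Nm,\beta\mu)$, then $k'_j=\beta\sum_iB_{ji}k_i$, where $B=S_N+o(1)$ has the same zero entries as $S_N$. To see this, use (S2) and correct the error in the columns $i(j),i(j)\pm1$.
\item[(K3)] $k_i(v_0,1)>0$, and $\det(k_i,k_j,k_l)>0$ for cyclically ordered indices. Indeed, after normalising by $k_i(v_0,1)$, the $k_i$ form a locally strictly convex polygon that winds once monotonically around the form $t$.
\item[(K4)] The direction of $k_i$ is within $O(1/m)$ of that of $\omega_{i/m}$, and $\ker k_i\cap\ker k_{i+1}$ is spanned by a vector $(z(i/m)+O(1/m),1)$.
\end{itemize}

\subsection{Webs and their refinements}

\begin{definition}
A \emph{web} is a family of smooth functions $u_i\colon\R^3\to\R$, $i\in\Z/m$, such that each $u_i-k_i$ is $\Z^3$-periodic and the \emph{sheets} $\{u_i\in\Z\}$ satisfy two conditions. At every point, the forms $du_i$ of the sheets through it are linearly independent. At triple points, $du_i\wedge du_j\wedge du_l>0$ when $i,j,l$ are cyclically ordered.

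A \emph{strand} is an intersection curve of two sheets with $i<j\le i+3$, oriented by $du_i\wedge du_j$. A \emph{vertex} is a triple point with $i<j<l\le i+6$.
\end{definition}

We view these sets in $\T^3$ or in $\R^3$ as convenient. Every vertex lies on a strand. By (K3) the map $(u_i,u_j,u_l)$ is proper of degree one, so it takes each integer value exactly once.

Given a \emph{width} $\zeta>0$, the \emph{slabs} are the sets $\{\mathrm{dist}(u_i,\Z)\le\zeta\}$. We always take $\zeta$ so small that the slabs satisfy the two conditions in the definition and their intersections are product neighbourhoods of the intersections of the sheets. The neighbourhood of a strand is its \emph{tube}, and that of a vertex is its \emph{cube}. Fix a smooth function $\sigma_0$ that is $0$ on $(-\infty,-1]$, is $1$ on $[1,\infty)$, and has positive derivative in between. Define the \emph{staircases}
\[
y_i=n+\sigma_0\big((u_i-n)/\zeta\big)\qquad\text{where }|u_i-n|\le\tfrac12,\ n\in\Z.
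\]
They are locally constant off the slabs, $|y_i-u_i|\le1$, and $dy_i\wedge dy_j\wedge dy_l\ge0$ everywhere for cyclically ordered indices.

By (K1), four consecutive covectors satisfy a unique relation $\sum_{a=0}^3c_ak_{i+a}=0$ with $c_0=1$, and $c=(1,-3,3,-1)+o(1)$. The \emph{defect} of the web is the supremum of the functions $|\sum_ac_au_{i+a}|$. We also put $\|w\|_i=\max_{|a|\le1}|k_{i+a}(w)|$, and for $y\in\R^m$ define $\pi_i(y)\in\R^3$ by $k_{i+a}(\pi_i(y))=y_{i+a}$ for $|a|\le1$.

We now define a \emph{refinement} with ratio $N$ and factor $\beta\le N^3/4$. Take $k'_j$ and $B$ from (K2). Let $\gamma_j\colon\R^3\to[-1,1]$ be $\Z^3$-periodic functions with Lipschitz constant at most $\beta\eps_N/2$ for $\|\cdot\|_{i(j)}$, and put
\[
G_j(y)=\beta\sum_iB_{ji}y_i+\gamma_j(\pi_{i(j)}(y)).
\]
Round the values of $G_j$ on $\Z^m$ down to multiples of $1/q$, add a constant $b_j\in(0,1/q)$ depending only on $j$ modulo $81N$, and interpolate multilinearly on unit cubes. Call the result $\widehat G_j$, and set $u'_j=\widehat G_j(y)$, where $y$ is the vector of staircases.

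\begin{lem}\label{l.refine}
For large $q\in\N$ and generic $b_j$, both depending only on $N$ and $\beta$, the $u'_j$ form a web with the following properties.
\begin{itemize}
\item[(i)] Each $du'_j$ is a non-negative combination of the $dy_i$. For $j<l\le j+6$, the form $du'_j\wedge du'_l$ is a non-negative combination of the $dy_i\wedge dy_{i'}$ with $i<i'$. New tubes lie in the interior of the union of old tubes, and new cubes lie in interiors of old cubes.
\item[(ii)] On an old cube, in the coordinates $u_i/\zeta$, the non-constant $u'_j$ belong to a finite list, up to integer constants and a shift of indices. The same holds for the functions defining new strands on a cross-section of an old tube. The lists, and a positive bound below which all new widths are allowed, depend only on $N,\beta,q,(b_j)$.
\item[(iii)] If the old defect is at most $100$, so is the new one.
\end{itemize}
\end{lem}

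We refer to the entries of the lists in (ii) as \emph{types}.

\begin{proof}
The $u'_j$ are smooth because $\sigma_0$ is flat at $\pm1$. Rounding commutes with adding integers, so $u'_j-k'_j$ is periodic. The partial derivatives of $\widehat G$ are averages of its increments, so $\beta^{-1}D\widehat G$ is admissible for large $q$. The increments are bounded multiples of $1/q$. Hence, up to integer constants, only finitely many polynomials occur as restrictions of the $\widehat G_j-b_j$ to unit cubes in the variables of their bands.

At any point of $\R^3$ at most three $y_i$ are non-integer, and their differentials are independent. It therefore suffices to check independence for the $\widehat G_j$ on open faces of dimension at most three, for at most four indices $j$ at a time. Split these indices into groups connected by overlapping bands. Different groups use disjoint variables. Within a group, the indices are distinct modulo $81N$, and there are finitely many polynomial maps to consider. By Sard's theorem, generic $b_j$ make all integer vectors regular values of all of them. This proves the first condition for a web. It also proves (ii), the uniform bound on widths following from compactness of the finitely many closed faces.

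The second condition and the first two claims in (i) follow from Lemma~\ref{l.tp} and Cauchy--Binet. On a new tube or cube, respectively two or three of the $dy_i$ in the relevant bands must be non-zero. So the rest of (i) follows from (S1).

Finally, let $c'$ be the relation among four consecutive $k'_j$. By (S1), $c'B$ is a relation among four consecutive $k_i$. By (S3) it equals $(N^{-3}+o(1))c$. So the new defect is at most $\frac13(100+9)+18$.
\end{proof}

\subsection{Sparse refinements}

When $\beta$ is small, the new vertices are far apart and can be placed individually. We place them so that their outgoing strands all enter the same old tube.

\begin{lem}\label{l.sparse}
There is an absolute constant $\eta>0$ such that, for every sufficiently large $\Lambda$, each web of defect at most $100$ has a refinement with $N=9$ and $\beta=1/\Lambda$ satisfying the following.
\begin{itemize}
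\item[(i)] Each new vertex lies in an old cube with consecutive indices $i-1,i,i+1$. This cube, called \emph{occupied}, contains no other new vertex and meets no fourth new sheet. In it, the three new functions have positive partial derivatives in $y_{i-1},y_i,y_{i+1}$. Above the vertex, each of the three double curves is an arc on which $dy_{i+1}>0$, ending in the interior of the top face.
\item[(ii)] Let a new strand have first index $j$, and put $i=i(j)$. Between consecutive vertices on it, $y_{i-1}-2y_i+y_{i+1}$ changes by at least $\eta\Lambda$ in absolute value.
\end{itemize}
The threshold for $\Lambda$ is absolute, and $q,b_j$ depend only on $\Lambda$.
\end{lem}

\begin{proof}
Here $c,C$ denote positive absolute constants. At any one time we consider new indices in a bounded window and old indices $i$ with $9i$ at bounded distance from it. By (K1), the norms $\|\cdot\|_i$ are then uniformly equivalent, and any three distinct $\Lambda k'_j$ form a uniformly non-degenerate basis. In particular, non-zero integer vectors have norm at least $c\Lambda$. The defect bound gives $\|\pi_i(y)-\pi_{i+1}(y)\|\le C$ on the range of the staircases.

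We shall choose $\gamma_j$ with Lipschitz constants at most $2\eps/\Lambda$, for a small absolute $\eps$. Put $L_j=k'_j+\gamma_j$. Any three of the $\Lambda L_j$ in the window form a uniformly bi-Lipschitz homeomorphism of $\R^3$, and for $q\ge\Lambda$ we have
\begin{equation}\label{e.close}
u'_j=L_j(\pi_i(y))+O(1/\Lambda).
\end{equation}

\smallskip\noindent\textbf{Separation.} Choose the $\gamma_j$ one at a time. Let $Z$ be the set of points at which three previously chosen $L_l$, with $l$ within distance $100$ of $j$, take integer values. It has boundedly many points in each ball of radius $\Lambda$. So it is a union of boundedly many periodic $c\Lambda$-separated sets $Z_1,Z_2,\dots$. Let $h_s=10^{-s}h_0$. Starting with $\gamma_j=0$, add at each point of $Z_s$ in turn a bump of radius $c\Lambda/3$ and height $0$ or $3h_s$, periodically, so that $\mathrm{dist}(L_j,\Z)\ge h_s$ there. Later bumps reduce this distance by at most $h_s/3$. For a small absolute $h_0$, the Lipschitz constant is at most $\eps/\Lambda$. By the bi-Lipschitz property there is now an absolute $\eta_0>0$ such that
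\begin{equation}\label{e.sep}
\text{no four $L_j$ in a window of length $100$ are simultaneously within $\eta_0$ of $\Z$.}
\end{equation}

\smallskip\noindent\textbf{Placement.} Mark each point $w$ at which $L_{j_1},L_{j_2},L_{j_3}$ are integers, where $j_1<j_2<j_3\le j_1+6$. By \eqref{e.sep} and the bi-Lipschitz property, marked points that share an index are at least $c\Lambda$ apart.

Given $w$, choose $i$ with $|j_s-9i|\le7$ for all $s$. Then all three bands contain $i-1,i,i+1$. Choose, equivariantly, an old cube with these indices whose image under $\pi_i\circ y$ contains $w$. In its unit coordinates $(y_{i-1},y_i,y_{i+1})$, let $p=(\frac12,\frac12,1-\eps')$, with $\eps'$ a small absolute constant. For each $j=j_s$, the constant that would make $G_j(p)=L_j(w)$ if substituted for $\gamma_j$ is $\gamma_j(w)+O(1/\Lambda)$. The image of the cube under $\pi_{i(j)}\circ y$ lies within distance $C$ of $w$. So we can make $\gamma_j$ equal to this constant on that image by changing it by $O(1/\Lambda)$ within distance $C/\eps$ of $w$, keeping its Lipschitz constant at most $2\eps/\Lambda$. For large $\Lambda$ these changes do not interfere, and \eqref{e.sep} persists with $\eta_0/2$.

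The three $G_{j_s}$ are now affine on the cube, and all minors of their linear part are positive by Lemma~\ref{l.tp}. For large $q$, the unique new vertex with values $L_{j_s}(w)$ is therefore close to $p$. All new vertices arise in this way. The minors in columns $i-1,i$ show that the double curves are graphs of bounded slope over $y_{i+1}$, oriented upwards. They reach the interior of the top face if $\eps'$ is small. The three functions vary by $O(1/\Lambda)$ on the cube. Any other $u'_j$ that is non-constant there has $|j-9i|\le25$, and so avoids $\Z$ by \eqref{e.close} and \eqref{e.sep}. This proves (i).

\smallskip\noindent\textbf{Length.} Take consecutive vertices on a strand with indices $j,l$, and let $w$ be the difference of their images under $\pi_i\circ y$. Separation gives $\|w\|\ge c\Lambda$. By \eqref{e.close}, both $|\Lambda k'_j(w)|$ and $|\Lambda k'_l(w)|$ are at most $C\eps\|w\|+C$. By (K1), these two covectors and $k_{i-1}-2k_i+k_{i+1}$ form a uniformly non-degenerate basis. So the last covector has absolute value at least $c\|w\|$ on $w$, which is (ii).
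\end{proof}

\subsection{Generations}

Start with a linear web $\cW_0$, with $u_i-k_i$ generic constants in $[0,1]$ and $\mu=m^{2-\kappa}$. Its defect is less than $100$. Pass from one \emph{generation} to the next in three steps,
\begin{equation}\label{e.sequence}
\cW_n\longrightarrow\cW_n'\longrightarrow\cW_n''\longrightarrow\cW_{n+1}.
\end{equation}
The first is the refinement with $\gamma_j=0$, ratio $N$ and factor $\beta=\Lambda^2(81N)^{2-\kappa}$. The other two are given by Lemma~\ref{l.sparse}. We choose first $\Lambda$ and then $N$ large, so that in particular $\beta\le N^3/4$. Each generation multiplies $m$ by $81N$ and $\mu$ by $(81N)^{2-\kappa}$. So Lemma~\ref{l.cov} applies at all stages, with any prescribed accuracy, if the initial $m$ is large.

Only finitely many types occur in the whole sequence, whatever widths are chosen.

\begin{lem}\label{l.long}
If $\Lambda$ and then $N$ are large, every arc between consecutive vertices on a strand of $\cW_n''$ makes at least $34$ passages through cubes of $\cW_n$.
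\end{lem}

\begin{proof}
Let $y,y'$ be the staircases of $\cW_n,\cW_n'$, and let $i$ be the index in Lemma~\ref{l.sparse}(ii). For large $N$, the functions defining the strand, and also $y'_{i-1},y'_i,y'_{i+1}$, depend only on the $y_a$ with $|a-i/N|<5/2$. Outside cubes of $\cW_n$, only two of these $y_a$ have non-zero differential, and they are then constant along the strand. So if the arc makes $M$ passages, each of these $y_a$ changes by at most $M$. Since $y'=\beta By+O(1)$, Lemma~\ref{l.sparse}(ii) and (S3) give
\[
\eta\Lambda\le C+5\beta N^{-2}M
\]
with $C$ absolute. Take $\eta\Lambda\ge2C$, and note that $\beta N^{-2}\to0$ as $N\to\infty$.
\end{proof}

\section{Flows adapted to a web}\label{s.flows}

\subsection{Straightening a flow along a curve}

Let $\chi\colon[0,\infty)\to[0,1]$ be smooth and non-increasing, equal to $1$ on some interval $[0,\varrho_0]$ and to $0$ on $[1,\infty)$, with $|\varrho\chi'(\varrho)|\le\eps$. Such a function exists for every $\eps>0$.

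Let $(u,v,s)$ be positively oriented coordinates around the curve $u=v=0$, and write a flow as
\[
\Omega=X^u\,dv\wedge ds+X^v\,ds\wedge du+X^s\,du\wedge dv .
\]
The radial primitive of $du\wedge dv-\Omega$ is
\[
\alpha=\Big(\int_0^1\varrho\,(1-X^s)(\varrho u,\varrho v,s)\,d\varrho\Big)(u\,dv-v\,du)+\big(u\bar X^v-v\bar X^u\big)ds,
\]
where $\bar X=\int_0^1X(\varrho u,\varrho v,s)\,d\varrho$. To \emph{straighten} $\Omega$ at \emph{scale} $\delta$ is to replace it by $\widetilde\Omega=\Omega+d(\chi\alpha)$, with $\chi$ evaluated at $\sqrt{u^2+v^2}/\delta$.

\begin{lem}\label{l.straight}
\begin{itemize}
\item[(i)] $\widetilde\Omega=(1-\chi)\Omega+\chi\,du\wedge dv+O(\eps\sup|du\wedge dv-\Omega|)$, uniformly in $\delta$.
\item[(ii)] Suppose $0\le X^u\le CX^v$ and $X^v\le CX^u$. If $\zeta\le\varrho_0\delta/(1+C)$, then $du\wedge\widetilde\Omega\ge0$ where $|u|\le\zeta$, and $dv\wedge\widetilde\Omega\ge0$ where $|v|\le\zeta$.
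\item[(iii)] If $X^s\equiv1$, both statements remain true when $\chi$ is multiplied by a function of $s$ with values in $[0,1]$, and $\widetilde X^s\equiv1$.
\end{itemize}
\end{lem}

\begin{proof}
The error in (i) is $d\chi\wedge\alpha$, and $\alpha$ vanishes on the curve. For (ii), the form $du\wedge d\chi\wedge\alpha$ is a non-negative multiple of $v^2\bar X^u-uv\bar X^v$. Where $d\chi\ne0$ and $|u|\le\zeta$ we have $|v|\ge C|u|$, so this is non-negative. The argument for $v$ is symmetric. In (iii), $\alpha$ is a multiple of $ds$, so differentiating the extra factor produces no term.
\end{proof}

The same construction with the radial primitive at a point changes a flow into any prescribed closed form near that point. The result is again a convex combination of the two forms, up to $O(\eps)$.

\subsection{Adapted flows}

Near a vertex with indices $i<j<l$, let $(a,b,c)$ be $(u_i,u_j,u_l)$ minus their values at the vertex, and put $s=a-b+c$. The oriented double curves are the axes, with directions $e_1,-e_2,e_3$. Let $\mathcal K$ be the convex cone they span. Then $ds>0$ on $\mathcal K\setminus\{0\}$.

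The \emph{model} at scale $\delta$ is defined as follows. Start with $\Omega_E=i_E(da\wedge db\wedge dc)$, where $E=(e,e,1)$ and $e>0$ is small. Straighten it along those axes that are strands, with $s$ as third coordinate. Since $ds(E)=1$, Lemma~\ref{l.straight}(iii) applies. Multiply $\chi$ by $\chi_1(s/\delta)$, where $\chi_1$ is a fixed cutoff equal to $0$ on $[-10,10]$ and to $1$ outside $(-20,20)$. At occupied cubes, omit this factor on the $c$-axis. In either case the modifications have disjoint supports. Models at different scales differ only by a homothety and a constant factor.

The \emph{core} of the vertex is the part of its tubes where $|s|\le21\delta$. For an unoccupied cube, the model field is $E$ on the cube. On each tube it is $(1-\chi_1)E+\chi_1e_*$, with $e_*$ the direction of the axis. For an occupied cube, the field is $e_3$ on the whole tube around the $c$-axis.

\begin{definition}
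Fix constants $\vartheta,r_0>0$. A flow $\Omega$ is \emph{adapted} to a web, at scale $\delta$ and width $\zeta=\vartheta\delta$, if the following hold.
\begin{itemize}
\item[(A1)] All staircases are non-decreasing along orbits.
\item[(A2)] For some $\lambda>0$, the form $\Omega/\lambda$ equals the model on the ball of radius $r_0$ about each vertex, in the coordinates $(a,b,c)$, and equals $du_i\wedge du_j$ on the rest of each tube.
\end{itemize}
\end{definition}

\begin{prop}\label{p.adapted}
One can choose $e,\chi,\vartheta,r_0$ and $\delta_*>0$ with the following property. For any choice of scales at most $\delta_*$, all webs in \eqref{e.sequence} have adapted flows. The first flow $\Omega_0$ is cohomologous to the linear flow $(v_0,1)$, and $dt(X_0)/|X_0|$ has a positive lower bound independent of the scales. Each flow $\Omega$ and its successor $\Omega'$ are related as follows.
\begin{itemize}
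\item[(i)] $\Omega'-\Omega$ is exact and supported in the interior of the union of old tubes. Outside the old cores, $\Omega'$ is a positive multiple of $\Omega$, and the cross-sections of old tubes keep their total area. Also $\lambda'=\lambda\zeta^2$.
\item[(ii)] On an old core or cross-section, in the coordinates $u_i/\zeta$, the form $\Omega'/\lambda'$ belongs to a finite list that depends only on the new scale $\delta'$.
\item[(iii)] On an old core, $ds>0$ along the orbits of each of the next three flows.
\item[(iv)] If a new vertex lies in an occupied cube, every $\Omega'$-orbit starting in its ball of radius $r_0$ stays in the old tube around the $c$-axis until it leaves the core.
\end{itemize}
\end{prop}

\begin{proof}
Divide $\Omega$ by $\lambda\zeta^2$ and use the coordinates $u_i/\zeta$. By (A1) and Lemma~\ref{l.refine}(i), $du'_j(X)\ge0$ everywhere. In an unoccupied cube, where $X=E$, the inequality is strict on the new sheets. In an occupied cube it is strict at the new vertex, by Lemma~\ref{l.sparse}(i).

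We make two modifications. First, in a small ball about each new vertex, we change $\Omega$ into the form $\Omega_E$ of the new coordinates. Second, we straighten along every new strand at scale $\delta'$, with the factors $\chi_1$ prescribed by the models. As third coordinate we use the new $s$ in these balls and the old $s/\zeta$ away from them in the old core, interpolating in between. The balls and interpolations are fixed once for each type. In old tubes outside the cores, $\alpha$ is pulled back from the cross-section, so the third coordinate is irrelevant there. We now choose the constants in order.

\smallskip\noindent\textbf{Choice of $e$ and $\chi$.} By Lemma~\ref{l.refine}(i), the directions of the new strands in an old core, and of all three double curves at a new vertex, lie in $\mathcal K$. By Lemma~\ref{l.straight}(i), the fields we construct in the core are therefore, up to $O(e+\eps)$, convex combinations of vectors in $\mathcal K$ with lengths bounded above and below. The bounds depend only on the types. They do not depend on the length of the core, because outside the cube the new strands are parallel to an axis and the old field is bounded. The cone of a new vertex lies in $\mathcal K$, so the same reasoning applies through three refinements. Thus small $e$ and $\eps$ give (iii), and in particular the forms do not vanish in the cores.

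In an occupied cube, the same argument and Lemma~\ref{l.sparse}(i) give $dc(X')>0$ in the $c$-tube from slightly below the new vertex upwards. In that range the modifications stay away from the sides of the tube, where the field is $e_3$. This gives (iv). Outside the cores only the transverse density changes. It stays positive for small $\eps$ and keeps its integral, which gives (i).

Fix $e$. Decrease $\eps$ so that the first modification keeps $du'_j(X)>0$ for the three sheets at each new vertex. Also require the following. Suppose a new strand crosses a third sheet $l$ inside an old cube, at a point that is not a vertex. That cube is unoccupied, and $du'_l$ is positive both on the old field and on the strand, by the definition of a web. We require that it remain positive after straightening. We make the same requirement for $dc$ along the $c$-axis of the occupied model. By Lemma~\ref{l.straight}(i), these finitely many conditions hold for small $\eps$. Now fix $\chi$.

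\smallskip\noindent\textbf{Choice of $\vartheta$.} After the first modification, the hypothesis of Lemma~\ref{l.straight}(ii) holds near every new strand, with a constant $C\ge1$ independent of $\vartheta$ and of the scales. Indeed, in unoccupied cubes and near new vertices, both derivatives are positive and compactness applies. In the rest of an unoccupied core, they are $1-\chi_1$ times their values on $E$. In an occupied core, the two differentials are combinations of the same three $dy_i$ with comparable positive coefficients, and $dy_i(X)\ge0$. Outside the cores both derivatives vanish. Put $\vartheta=\varrho_0/(1+C)$.

\smallskip\noindent\textbf{Choice of $r_0$ and $\delta_*$.} Take $r_0$ so small that the first modification gives exactly $\Omega_E$ on the balls of radius $r_0$, and that these balls meet only three sheets. Distinct strands meet only at vertices. By finiteness of types, for small $\delta_*$ the straightenings have disjoint supports inside the old tubes, and each meets a third slab only near a triple point.

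Then (A2) holds. For (A1), the two slabs of a strand are covered by Lemma~\ref{l.straight}(ii). A third slab inside an old cube is either avoided because of $\chi_1$, or covered by the choice of $\chi$. All other triple points lie outside the old cores, where the direction of the flow is unchanged. Finally, (ii) holds because every choice depends only on the type, on which cubes are occupied, and on $\delta'$.

The flow $\Omega_0$ is obtained from the linear flow $(v_0,1)$ by the same two modifications, with $\lambda=1$. All $du_i$ are positive on the linear flow by (K3). The form $dt$ is positive on it and on the double curves at the vertices, by (K1). So this adds only finitely many conditions on the constants.
\end{proof}

Let $\Omega_n$ be the flow adapted to $\cW_n$, at scale $\delta_n$. We use the scale $\delta_{n+1}$ for all three of $\cW'_n,\cW''_n,\cW_{n+1}$. Note that no cube of $\cW_n$ is occupied.

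We also need a way to stop the construction. Straighten $\Omega_n$, at the fixed scale $\delta_*$, along only those strands of $\cW'_n$ that have indices $(3j,3j+1)$. Omit the first modification and the factors $\chi_1$. These strands are pairwise disjoint and cross every third sheet positively. So the proof above applies, after including these crossings in the choice of $\chi$. It gives a flow $\Omega_n^*$ with properties (i) and (ii), along which $s$ increases in the cores of $\cW_n$, and such that
\begin{equation}\label{e.star}
\begin{gathered}
\text{the staircases of $\cW'_n$, with width $\vartheta\delta_*$, are non-decreasing along $\Omega_n^*$,}\\
\text{and the strands with indices $(3j,3j+1)$ are periodic orbits.}
\end{gathered}
\end{equation}

\subsection{Towers}

In each model with $\delta=1$, the field is bounded and $s$ increases at unit speed. Choose an embedding of $Q$ into the plane $s=30$, with constant positive Jacobian, such that
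\begin{itemize}
\item every orbit that meets the core passes through the image of $(-1,1)^2$;
\item the image of the spare zone $T$ is disjoint from the three slabs.
\end{itemize}
This is possible because the complement of the slabs has components of infinite area. We use the same Jacobian for all models. After rescaling, and decreasing $\delta_*$, we obtain a transverse disk $D_\xi$ within distance $r_0$ of each vertex $\xi$ of $\cW_n$. We identify it with $Q$. Let $\Sigma_n$ be the union of these disks. Surgeries of $\Omega_n$ are taken along $\Sigma_n$.

Near the spare zones of $\Sigma_n$, all later flows equal $\Omega_n$ and all later staircases are locally constant.

\begin{prop}\label{p.towers}
There is $P\in\N$, independent of $n$ and of the scales, such that the following hold.
\begin{itemize}
\item[(i)] $\Omega_{n+1}\cong\Omega_n[g_n]$ and $\Omega_n^*\cong\Omega_n[g_n^*]$, where $g_n$ and $g_n^*$ restrict to elements of $\cD$ on each disk.
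\item[(ii)] Each disk of $\Sigma_{n+1}$ has $32$ embeddings into the squares $(-1,1)^2$ of $\Sigma_n$, with constant Jacobian $(\vartheta\delta_{n+1})^6$. All their images are disjoint, and each disk of $\Sigma_n$ contains at most $P$ of them. For any surgery maps $f_1,\dots,f_{32}$ on $\Sigma_{n+1}$,
\[
\Omega_{n+1}[f_{32}\circ\dots\circ f_1]\cong\Omega_n[\tilde f\circ g_n],
\]
where $\tilde f$ acts on the image of each $k$-th embedding as the copy of $f_k$, and is the identity elsewhere.
\item[(iii)] These equivalences are the identity near the spare zones of $\Sigma_0,\dots,\Sigma_n$.
\item[(iv)] On each disk, $g_n$, $g_n^*$ and the embeddings belong to a finite list that depends only on the value of $\delta_{n+1}$.
\end{itemize}
\end{prop}

\begin{proof}
Around each vertex of $\cW_n$, take the flow box formed by the orbits from $s=-30\delta_n$ to the square $(-1,1)^2\subset D_\xi$. It contains the core. Outside these boxes, $\Omega_n$ and $\Omega_{n+1}$ have the same oriented orbits. On each tube segment between boxes, they induce area forms on the cross-section that agree near the boundary and have equal integrals. Choose a compactly supported diffeomorphism between these forms, once for each entry of the finite list, and apply it along the whole segment.

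This identifies the two flows outside the boxes. By Proposition~\ref{p.adapted}(iii), all orbits of both flows cross each box from bottom to top. Extend the identification along orbits from the bottom. The mismatch at the top is an element of $\cD$, which we take as $g_n$. The same argument gives $g_n^*$, and (i) follows.

A disk of $\Sigma_{n+1}$ lies in an occupied cube of $\cW''_n$. By Proposition~\ref{p.adapted}(iv), the whole disk flows into one outgoing tube of $\cW_n''$. It follows this tube until the next core of $\cW_n''$. By Lemma~\ref{l.long}, it crosses the tops of the boxes at least $32$ times on the way. The first $32$ crossings, followed by the identification above, define the embeddings. Different disks start in different occupied cubes, so they sweep out disjoint embedded cylinders. Distributing the factors $f_k$ along these cylinders gives the equivalence in (ii).

The number of images in one disk is bounded by the number of strands of $\cW_n''$ through three cross-sections of tubes of $\cW_n$. This depends only on types. If $\lambda_n$ is the constant in (A2) for $\Omega_n$, then $\lambda_{n+1}=\lambda_n(\vartheta\delta_n)^2(\vartheta\delta_{n+1})^4$. So the Jacobian is $\lambda_{n+1}\delta_{n+1}^2/(\lambda_n\delta_n^2)=(\vartheta\delta_{n+1})^6$.

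All changes take place near the tubes and boxes of $\cW_n$, which gives (iii). For (iv), apply Lemma~\ref{l.refine}(ii) and Proposition~\ref{p.adapted}(ii) three times. After rescaling a box of $\cW_n$ by $1/\delta_n$, there are finitely many possibilities for the subsequent strands, tubes and flows in it. Each embedding is the holonomy from a disk of $\Sigma_{n+1}$ to the cross-section of its tube, followed by the inclusion of that cross-section in the top of a box and the chosen identification. Each of these three maps comes from a finite list.
\end{proof}

\section{Smooth realisation: Proof of Theorem~\ref{t.main}}\label{s.proof}

\subsection{Choice of the scales}

Take $A$ and $\nu_*$ from Proposition~\ref{p.compress}, for the number $P$ just obtained. Put $\nu_n=A(\vartheta\delta_{n+1})^6$, which is at most $\nu_*$ if $\delta_*$ is small. On each disk of $\Sigma_n$, choose an element of $\cD$ that carries the embeddings of Proposition~\ref{p.towers} to distinct standard embeddings \eqref{e.standard} with $\nu=\nu_n$. Make this choice once for each entry of the finite list, and call the resulting map $a_n$.

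Fix numbers $\delta_*\ge\delta(1)>\delta(2)>\dots$ tending to $0$, with corresponding values $\nu(l)$. Let $\mathcal G_l\subset\cD$ be the set of all maps that can occur on a disk as $g_n^*$, $a_ng_n$ or $a_n^{-1}$ when $\delta_{n+1}=\delta(l)$. It is finite and does not depend on $n$ or on the other scales. By Proposition~\ref{p.approx}, there are integers $n_1<n_2<\dots$ such that, for $n\ge n_l$, we have $\nu(l)^{-l}\le2^n$ and
\begin{equation}\label{e.native}
\begin{gathered}
\text{each map in $\mathcal G_l$ is a product of $2^n$ letters}\\
\text{of $l$-size at most $1$ and $l$-error at most $\nu(l)^{ln}$.}
\end{gathered}
\end{equation}
Set $\delta_{n+1}=\delta(l)$ for $n_l\le n<n_{l+1}$, and fix these factorisations. For $n<n_1$, set $\delta_{n+1}=\delta(1)$ and regard each map as a single letter. Take $\delta_0=\delta(1)$. Then $\nu_n$ is non-increasing and tends to $0$.

\subsection{Moving the surgeries to the first generation}

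Fix a depth $d$. For $n=d,d-1,\dots,0$ we define a map $W_n$ of $\Sigma_n$ that is, on each disk, a product of at most $20\cdot2^n$ letters. Start with $W_d=g_d^*$.

Given $W_{n+1}$, pad its words with trivial letters and cut each into $32$ consecutive blocks of length $\lceil20\cdot2^{n+1}/32\rceil$. Assign the blocks, in the order in which they act, to the $32$ embeddings. On each disk of $\Sigma_n$, apply Proposition~\ref{p.compress} to the first letters of all blocks assigned to it, then to the second letters, and so on. Let $U_n$ be the composition of the results, and put
\[
W_n=a_n^{-1}\circ U_n\circ(a_ng_n).
\]
Its length is at most $2\cdot2^n+8\lceil20\cdot2^{n+1}/32\rceil\le20\cdot2^n$.

By Proposition~\ref{p.towers}(ii), $\Omega_n[W_n]\cong\Omega_{n+1}[W_{n+1}j_{n+1}]$, where $j_{n+1}$ is supported in the spare zones of $\Sigma_{n+1}$. By part (iii) of that proposition, these equivalences can be composed. Hence
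\begin{equation}\label{e.equiv}
\Omega_0[W_0]\ \cong\ \Omega_d^*\ \text{with additional surgeries in the spare zones of }\Sigma_1,\dots,\Sigma_d .
\end{equation}
The staircases in \eqref{e.star} are constant near each component of these zones, and the strands avoid them. So the flow on the right still satisfies \eqref{e.star}.

\begin{lem}\label{l.bounded}
For each $r$, the $\cC^r$ norm of $W_0$ is bounded independently of $d$.
\end{lem}

\begin{proof}
Let $\sigma_n$ and $\eps_n$ be the largest $r$-size and $r$-error of a letter of $W_n$. Choose $n_*\ge n_r$ with $C_r\nu_{n_*}\le\frac14$. For $n_*\le n<d$, Proposition~\ref{p.compress} and \eqref{e.native} give
\[
\sigma_n\le\tfrac14\sigma_{n+1}+C_r2^n,\qquad \eps_n\le\max\{\nu_n^{rn},\ \nu_n^{-r}\eps_{n+1}\}.
\]
For $d\ge n_*$ we also have $\sigma_d\le1$ and $\eps_d\le\nu_d^{rd}$. Since $\nu_{n+1}\le\nu_n$, downward induction yields $\sigma_n\le2C_r2^n$ and $\eps_n\le\nu_n^{rn}$ for $n\ge n_*$. The remaining $n_*$ steps involve finitely many fixed letters and constants. So $\sigma_0$ and $\eps_0$ are bounded independently of $d$, and $W_0$ has at most $20$ letters on each disk.
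\end{proof}

\subsection{Passing to the limit}

Choose a torus $\{t=t_0\}$ containing no vertex of $\cW_0$. It is a global section of $\Omega_0$. If $\delta_*$ is small, each disk of $\Sigma_0$ can be pushed a short way along the flow into a level set of $t$, without meeting this section. Thus $\Omega_0[W_0]$ has a return map to the section, isotopic to the identity. It is a composition of fixed holonomies and fixed conjugates of the restrictions of $W_0$ to the disks. Let $F_d$ be the lift defined by the flow.

The return map preserves the restriction of $\Omega_0$, a fixed area form of total area one. Its mean rotation vector is $v_0$. Indeed, the integral of $(F_d(z)-z,1)$ over the section equals the integral of the vector field over $\T^3$, which depends only on the cohomology class of the flow. By Lemma~\ref{l.bounded}, the $F_d$ are bounded in every $\cC^r$ norm. So are their inverses, because area is preserved. Along a subsequence they converge in $\cC^\infty$ to a lift $F$ of an area-preserving diffeomorphism with mean rotation vector $v_0$.

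Let $k_j$ be the covectors of $\cW'_d$. Each staircase differs from its covector by a bounded function, and equivalences lift to maps at bounded distance from the identity. By \eqref{e.star} and \eqref{e.equiv}, each $k_j$ is therefore bounded below on the displacements of forward orbit segments. Hence
\begin{equation}\label{e.upper}
\rho(F_d)\subset\{v:k_j(v,1)\ge0\text{ for all }j\}.
\end{equation}
For each $j$ there is also a periodic orbit whose homology class lies in $\ker k_{3j}\cap\ker k_{3j+1}$. This class is non-zero because the orbit crosses the section. By (K4), its rotation vector is $z(3j/m)+O(1/m)$, where $m$ is the number of indices of $\cW'_d$. Together with \eqref{e.upper}, (K4) and convexity, this shows that $\rho(F_d)\to K$.

By upper semicontinuity, $K\subset\rho(F)$. So $\rho(F)$ has interior, and the second part of Proposition~\ref{p.cont} gives $\rho(F)=K$. Finally, by Moser's theorem, a smooth conjugacy isotopic to the identity turns the invariant area form into the standard one. This proves Theorem~\ref{t.main}.\qed

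\begin{proof}[Proof of Corollaries~\ref{c.disk} and \ref{c.translate}]
For $q\ge1$, the number $3q^2$ is not a sum of two squares. So $\big||p|^2-3q^2\big|\ge1$, and the disk of radius $\sqrt3$ satisfies \eqref{e.dio} with $\tau=1$.

Now let the radius of a disk, or the translation vector of a fixed oval, range over a bounded set. For each $q$ there are $O(q^2)$ relevant vectors $p$. For each of them, the parameters with $\mathrm{dist}(p,q\,\partial K)<q^{-3}$ have measure $O(q^{-4})$. By Borel--Cantelli, almost every parameter satisfies only finitely many of these inequalities, and almost surely none of the distances is zero. So \eqref{e.dio} holds with $\tau=3$. Apply Theorem~\ref{t.main}, with $v_0=0$ for the disks.
\end{proof}

\section{Questions and final remarks}\label{s.questions}

\subsection{The arithmetic condition}

Condition \eqref{e.dio} allows the covectors to grow more slowly than $m^2$. This is what makes the arcs in Lemma~\ref{l.long} long, and Lemma~\ref{l.cov} fails near a rational boundary point.
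\begin{itemize}
\item Can \eqref{e.dio} be replaced by a subexponential lower bound?
\item Does Theorem~\ref{t.main} extend to ovals with rational boundary points at which the tangent has rational slope, such as the unit disk?
\end{itemize}

\subsection{Analytic maps and mode-locking}

The construction uses compactly supported profiles, so it does not apply to analytic families such as the kicked Harper model.
\begin{itemize}
\item Can an oval be the rotation set of a real-analytic diffeomorphism?
\end{itemize}
The examples are not mode-locked in the $\cC^\infty$ topology. Indeed, Lemma~\ref{l.cov} gives $k_j(z(j/m),1)<0$, so $\rho(F_d)\ne K$ by \eqref{e.upper}. They are therefore compatible with a positive answer to the following question.
\begin{itemize}
\item Is the rotation set of a $\cC^\infty$-generic Hamiltonian diffeomorphism of $\T^2$ a rational polygon?
\end{itemize}

\section*{Appendix}

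\begin{proof}[Proof of Proposition~\ref{p.approx}]
Let $m$ be a large integer and $h=1/m$. A family of functions is $O(h^a)$ if each of its $\cC^r$ norms is at most a constant times $h^a$. Subdividing a smooth path in $\cD$, write $g$ as a product of $m$ maps of the form $\id+O(h)$, uniformly in the factors.

\smallskip\noindent\textbf{Claim.} \emph{Let $a\ge1$ and $\varrho<\varrho'<2$. Let $e=\id+O(h^a)$ be area-preserving and supported in $[-\varrho,\varrho]^2$. For small $h$, we have $e=w\circ e'$, where $w$ is a product of at most $m$ commutators $[H_\varphi,V_\psi]$ with small profiles of size $O(h^{1/2})$, and $e'=\id+O(h^{3a/2})$ is supported in $[-\varrho',\varrho']^2$.}

\smallskip
Write $e(x,y)=(X,Y)$. The form $(X-x)\,dY-(Y-y)\,dx$ is closed, so it equals $dG$ for a function $G=O(h^a)$ supported in $[-\varrho,\varrho]^2$. Comparing coefficients gives
\[
e=\id+(G_y,-G_x)+O(h^{2a}).
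\]
Let $\chi_0$ be a cutoff equal to $1$ on $[-\varrho,\varrho]$ and supported in $(-\varrho',\varrho')$. Let $t_1,t_2,\dots$ be the real trigonometric basis of period $4$. Then
\[
G(x,y)=\sum_{j,l}c_{jl}\,(\chi_0t_j)(x)\,(\chi_0t_l)(y),\qquad |c_{jl}|\le C_ph^a(j+l)^{-p}\quad\text{for all }p.
\]
Put $\psi_{jl}=|c_{jl}|^{1/2}\chi_0t_j$ and $\varphi_{jl}=\mathrm{sign}(c_{jl})|c_{jl}|^{1/2}\chi_0t_l$. Their $\cC^r$ norms are at most $C_{r,p}h^{a/2}(j+l)^{-p}$ for all $r,p$. Taylor's formula gives
\[
[H_\varphi,V_\psi]=\id+\big(\varphi'(y)\psi(x),\,-\varphi(y)\psi'(x)\big)+\text{remainder},
\]
where the $\cC^r$ norm of the remainder is at most a constant times the cube of the larger $\cC^{r+3}$ norm of the two profiles. Let $w$ be the product of the commutators $[H_{\varphi_{jl}},V_{\psi_{jl}}]$ over $j,l\le\sqrt m$. The remainders sum to $O(h^{3a/2})$. The errors due to composition are $O(h^{2a})$, and the omitted Fourier tail is smaller than every power of $h$. Hence $w=e+O(h^{3a/2})$. For small $h$, the map $w$ is supported in $[-\varrho',\varrho']^2$. This proves the claim.

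Apply the claim $s$ times to each of the $m$ factors of $g$, with a fixed increasing sequence of supports. This writes $g$ as a product of at most $sm^2$ letters, with profiles $O(h^{1/2})$ and errors $O(h^{(3/2)^s})$. Choose $s$ with $(3/2)^s>2k$, take $m=\lfloor\sqrt{M/s}\rfloor$, and pad with trivial letters.
\end{proof}

\begin{thebibliography}{MZ91}\small
\bibitem[Av]{Av} A.~Avila, Distortion elements in $\mathrm{Diff}^\infty(\R/\Z)$, arXiv:0808.2334.
\bibitem[BT]{BT} P.~Berger and D.~Turaev, Generators of groups of Hamiltonian maps, arXiv:2210.14710.
\bibitem[BCH]{BCH} P.~Boyland, A.~de Carvalho and T.~Hall, New rotation sets in a family of torus homeomorphisms, \emph{Invent. Math.} 204 (2016).
\bibitem[dB]{dB} N.~G.~de Bruijn, Algebraic theory of Penrose's non-periodic tilings of the plane, \emph{Indag. Math.} 43 (1981).
\bibitem[Ca]{Ca} J.~W.~S.~Cassels, \emph{An Introduction to the Geometry of Numbers}, Springer, 1959.
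\bibitem[Fr]{Fr} D.~Fried, The geometry of cross sections to flows, \emph{Topology} 21 (1982).
\bibitem[GK]{GK} P.-A.~Guih\'eneuf and A.~Koropecki, Stability of the rotation set of area-preserving toral homeomorphisms, \emph{Nonlinearity} 30 (2017).
\bibitem[JKT]{JKT} T.~J\"ager, A.~Koropecki and F.~A.~Tal, On the onset of diffusion in the kicked Harper model, arXiv:2003.00551.
\bibitem[Jia]{Jia} R.-Q.~Jia, Total positivity of the discrete spline collocation matrix, \emph{J. Approx. Theory} 39 (1983).
\bibitem[Kw92]{Kw92} J.~Kwapisz, Every convex polygon with rational vertices is a rotation set, \emph{Ergodic Theory Dynam. Systems} 12 (1992).
\bibitem[Kw95]{Kw95} J.~Kwapisz, A toral diffeomorphism with a nonpolygonal rotation set, \emph{Nonlinearity} 8 (1995).
\bibitem[LCT]{LCT} P.~Le Calvez and F.~A.~Tal, Forcing theory for transverse trajectories of surface homeomorphisms, \emph{Invent. Math.} 212 (2018).
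\bibitem[Liu]{Liu} X.-C.~Liu, The rational case of the Franks--Misiurewicz conjecture, arXiv:2612.30170.
\bibitem[MZ89]{MZ89} M.~Misiurewicz and K.~Ziemian, Rotation sets for maps of tori, \emph{J. London Math. Soc.} 40 (1989).
\bibitem[MZ91]{MZ91} M.~Misiurewicz and K.~Ziemian, Rotation sets and ergodic measures for torus homeomorphisms, \emph{Fund. Math.} 137 (1991).
\bibitem[Mo]{Mo} J.~Moser, On the volume elements on a manifold, \emph{Trans. Amer. Math. Soc.} 120 (1965).
\bibitem[Pa]{Pa} A.~Passeggi, Rational polygons as rotation sets of generic homeomorphisms of the two torus, \emph{J. London Math. Soc.} 89 (2014).
\bibitem[SW]{SW} I.~J.~Schoenberg and A.~Whitney, On P\'olya frequency functions III, \emph{Trans. Amer. Math. Soc.} 74 (1953).
\bibitem[Sch]{Sch} S.~Schwartzman, Asymptotic cycles, \emph{Ann. of Math.} 66 (1957).
\bibitem[Sei]{Sei} \emph{A smooth counterexample to the Hamiltonian Seifert conjecture in dimension four}, preprint, arXiv:2612.39742.
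\bibitem[Sm]{Sm} S.~Smale, Diffeomorphisms of the 2-sphere, \emph{Proc. Amer. Math. Soc.} 10 (1959).
\bibitem[Tu]{Tu} D.~Turaev, Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps, \emph{Nonlinearity} 16 (2003).
\end{thebibliography}

\end{document}
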